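\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\uu}{\mathfrak u}
\newcommand{\m}{\mathfrak m}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
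\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of Proper Domains]{Benz\'ecri Compactness and Rigidity of Proper Domains in Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Benz\'ecri's compactness theorem, a properly convex domain in $\RP^n$ can be rescaled near any boundary point without degenerating. We prove that in every flag manifold of a real simple Lie group, other than the projective spaces and the boundaries of rank one groups, the only proper domain with this property is Nagano's bounded symmetric domain. In particular there is no such domain unless the unipotent radical is abelian.

This proves the conjecture of van Limbeek and Zimmer for real, complex, and quaternionic Grassmannians, and determines exactly the flag manifolds whose proper almost-homogeneous domains are rigid. It also shows that the non-constant leaf maps of $\mathrm{PSL}(4,\R)$ Hitchin representations have no counterpart in these geometries.
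\end{abstract}

\section{Introduction}

A properly convex domain in $\RP^n$ has bounded shape as seen from any of its points: a projective change of coordinates moves the point to the origin and traps the boundary between two fixed spheres. This is Benz\'ecri's compactness theorem \cite{Bz}. The domains it applies to are plentiful. They include non-symmetric divisible domains \cite{Be}, and the leaves of the projective structures that Guichard and Wienhard attach to $\mathrm{PSL}(4,\R)$ Hitchin representations \cite{GW08}. Nolte \cite{No} showed that these leaves vary unless the representation is Fuchsian, and deduced that Benz\'ecri's space of domains has minimal closed sets that are not points.

Hitchin representations in general are holonomies of structures modelled on other flag manifolds \cite{GW12}, and one would like to know which of these support a similar theory. Van Limbeek and Zimmer conjectured that domains with large symmetry groups are rigid in almost all of them \cite{LZ,Zi}. We find the exact range of this rigidity, and show that it needs no symmetry group. Rescaling alone forces it.

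To state our results, let $G$ be a connected noncompact simple Lie group with trivial center, $P$ a proper parabolic subgroup, and $X=G/P$. An \emph{affine chart} is a translate of the open Bruhat cell. A domain (connected open set) $\Omega\subset X$ is \emph{proper} if its closure lies in an affine chart. Write $\Aut(\Omega)$ for its stabilizer in $G$. Then $\Omega$ is \emph{divisible} if a discrete subgroup of $\Aut(\Omega)$ acts cocompactly, \emph{quasi-homogeneous} if $\Aut(\Omega)$ does, and \emph{almost-homogeneous} if every boundary point is in the closure of an $\Aut(\Omega)$-orbit in $\Omega$. For proper domains each condition implies the next, and the last implies the following one.

\begin{definition}\label{def-squeezed}
A proper domain $\Omega$ is {\rm squeezed} if for each $y\in\partial\Omega$ there are a point $o\in X$, an open neighborhood $O$ of $o$, a compact subset $K$ of an affine chart, and elements $g_n\in G$ so that
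\[ g_no\to y\qquad\text{and}\qquad g_nO\subset\Omega\subset g_nK\ \text{ for all }n. \]
\end{definition}

Every properly convex domain in $\RP^n$ is squeezed, by Benz\'ecri's theorem.

When the unipotent radical of $P$ is abelian, $X$ is called a \emph{Nagano space}. In this case let $\uu_x$ be the nilradical of the stabilizer of $x\in X$ in the Lie algebra $\g$ of $G$, and let $\tau$ be a Cartan involution. Then
\begin{equation}\label{eq-standard}
\exp\{Y-\tau Y\mid Y\in\uu_x\}\cdot x
\end{equation}
is a proper domain and a model of a symmetric space of nonpositive curvature \cite{Na}. We call such domains \emph{standard}. They form a single $G$-orbit. In a Grassmannian, the matrices of operator norm less than $1$ form a standard domain.

By a \emph{projective space} we mean $\K\PP^n$, for $\K=\R,\mathbb C,\mathbb H$, or $\mathbb O$, with $G$ the identity component of its full projective group. We prove:

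\begin{theorem}\label{thm-main}
Suppose that $G$ has real rank at least $2$ and $X$ is not a projective space. If $\Omega\subset X$ is a squeezed domain, then $X$ is a Nagano space and $\Omega$ is standard.
\end{theorem}

No convexity or boundary regularity is assumed. The hypotheses on $X$ are sharp:

\begin{theorem}\label{thm-dichotomy}
Let $X\neq\RP^1$. The following are equivalent:
\begin{enumerate}
\item $G$ has real rank at least $2$ and $X$ is not a projective space,
\item Every squeezed domain in $X$ is standard,
\item Every proper almost-homogeneous domain in $X$ is standard,
\item Every proper quasi-homogeneous domain in $X$ is standard.
\end{enumerate}
\end{theorem}

If $X$ is not a Nagano space, (2)--(4) say that there are no such domains. The following special case contains Conjecture 1.7 of \cite{LZ}, which was made for convex domains.

\begin{corollary}\label{cor-grassmannian}
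Let $\K=\R,\mathbb C$, or $\mathbb H$ and $p,q\geq2$. Every proper divisible domain in $\mathrm{Gr}_p(\K^{p+q})$ is the set of positive definite $p$-planes for a Hermitian form of signature $(p,q)$.
\end{corollary}

\subsubsection{Leaves}
Under the hypotheses of Theorem \ref{thm-main}, any family of domains that obeys Benz\'ecri's theorem has at most one member up to equivalence. So the topology studied in \cite{Bz,No} collapses, and leaf maps collapse with it.

\begin{corollary}\label{cor-leaves}
Let $X$ be as in Theorem \ref{thm-main}. Let $M$ be a closed manifold with a foliation whose leaves are dense and carry continuously varying $(G,X)$-structures. If the developed image of every leaf is a proper domain, then all of these images are standard.
\end{corollary}

By the main theorem of \cite{No}, this fails for $X=\RP^2$ and the semi-stable foliation of the unit tangent bundle of a surface. The case of a single leaf classifies the developed images of proper $(G,X)$-structures on closed manifolds.

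\subsection{Outline of Proof of Thm. \ref{thm-main}}
Rescaling at a boundary point produces a \emph{face}: an open piece of a smaller flag manifold inside $\partial\Omega$. It comes with an open family of Schubert varieties that contain the face and miss $\Omega$. At a point touched by a ball from inside $\Omega$, all of these varieties are tangent to the ball. We show that this forces $X$ to be a Nagano space, and that the natural projection of $X$ to the face maps $\Omega$ into $\Ob$.

Cotangent vectors to $X$ are elements of $\g$. Let $\q\subset\g$ be the span of the conormals to inner balls. Its orthogonal complement is the Lie algebra $\h$ of $\Aut(\Omega)$. Our aim is the inclusion $[\q,\q]\subset\h$, from which the symmetric structure follows. We obtain it by composing projections between three faces.

The argument splits according to the dimension $m$ of the \emph{photons} of $X$, the spheres that take the place of projective lines. If $m=1$, the projections are positive operators and the Perron--Frobenius theorem applies.

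The main difficulty is the case $m\geq2$. Here $\Omega$ meets a photon in an open subset of a M\"obius sphere, which a priori may be as wild as a quasi-Fuchsian disc. We restrict to a polar space inside $X$ and use perspectivities between its lines to show that the faces are round. We then show that $\Omega$ meets certain grids in products, and use this to transfer roundness to every photon. Roundness produces unipotent automorphisms of $\Omega$.

\subsection{Context and Related Results}

\subsubsection{The Conjecture}
Van Limbeek and Zimmer \cite{LZ} proved that convex divisible domains in $\mathrm{Gr}_p(\R^{2p})$, $p>1$, are standard. Zimmer \cite{Zi} excluded proper quasi-homogeneous domains when $P$ is not maximal. He conjectured that convex divisible domains are homogeneous in all flag manifolds except real projective spaces (\cite{Zi}, Conjecture 2.6). Proper almost-homogeneous domains were classified in Shilov boundaries of tube type by Galiay \cite{Ga24}, and in Einstein universes by Chalumeau and Galiay \cite{CG}.

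Galiay \cite{Ga26} has since studied the metric geometry of domains in Nagano spaces of real type. Conjecture 1.9 there reformulates the problem: outside a short list of exceptions, proper almost-homogeneous domains should exist only in Nagano spaces and be standard. Theorem \ref{thm-dichotomy} proves this, with the exact list of exceptions.

For complex $G$, divisible domains can also be approached by the methods of Frankel \cite{Fr} and of Kobayashi and Ochiai \cite{KO}. Those methods use compact quotients and holomorphic structure, neither of which is available here.

\subsubsection{The Excluded Cases}
The non-standard domains we give in complex, quaternionic, and octonionic projective spaces are homogeneous, and we do not claim that they are divisible. This paper does not decide whether \emph{divisible} domains in these spaces are standard. See \cite{Zi16} and \S2 of \cite{Zi} for results in that direction.

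\subsubsection{Sources of the Methods}
The use of photons in this problem comes from \cite{LZ,Ga24,CG}. Supporting Schubert varieties come from Zimmer's notion of dual convexity \cite{Zi}. Definition \ref{def-squeezed} is modelled on uniform squeezing in several complex variables \cite{Ye}. Groups of projectivities are classical in the theory of buildings \cite{Ti}, and were applied to higher rank rigidity by Leeb \cite{Le}. The identities used for $m=1$ are those of extremal elements \cite{CSUW}.

\vspace{0.25cm}
\noindent\textbf{Organization.} Background on flag manifolds is in \S\ref{sec-flags}, and on Nagano spaces in \S\ref{sec-nagano}. All of the results above are proved in \S\ref{sec-proofs}. A classical fact about M\"obius groups is proved in the appendix.

\section{Proper Domains in Flag Manifolds}\label{sec-flags}

\subsection{Transversality and Weights}\label{sub-weights}
Let $\langle\cdot,\cdot\rangle$ be a positive multiple of the Killing form. For $x\in X$, let $P_x$ be its stabilizer, $\p_x$ the Lie algebra of $P_x$, and $\uu_x=\p_x^\perp$ the nilradical. We identify $T_x^*X$ with $\uu_x$. Let $X^*$ be the opposite flag manifold, for which we use the same notation. For $\xi\in X^*$, let $Z_\xi\subset X$ be the set of points not transverse to $\xi$. Affine charts are the complements of the sets $Z_\xi$.

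There is an irreducible real representation $V$ of a finite cover of $G$, with equivariant embeddings $X\subset\PP(V)$ and $X^*\subset\PP(V^*)$, so that $[v]$ and $[\phi]$ are transverse if and only if $\phi(v)\ne0$. Nonempty open subsets of $X$ and $X^*$ span $V$ and $V^*$. See \S4 of \cite{Zi}.

Roots and weights are always restricted roots and weights of a maximal split torus $A$. By the Bruhat decomposition, any two parabolic subgroups contain a common such torus. The points of $X$ fixed by $A$ are the weight lines of the extreme weights, and the points of $X^*$ fixed by $A$ are their duals. If $x$ has weight $\omega$, then $\uu_x$ is the sum of the $\g_\gamma$ with $\omega(\gamma^\vee)>0$.

A proper parabolic subgroup $R$ has unique closed orbits $X_R\subset X$ and $X_R^*\subset X^*$. A point $x$ lies in $X_R$ exactly when $P_x\cap R$ contains a minimal parabolic subgroup. Suppose the Lie algebra of $R$ is the sum of the nonnegative eigenspaces of $\lambda\in\mathrm{Lie}(A)$. Then $X_R$ consists of the points of $X$ in the top eigenspace of $\lambda$ on $V$. Likewise $X_R^*$ consists of the points of $X^*$ in the dual of the bottom eigenspace. In particular $X_R\subset Z_\xi$ for all $\xi\in X_R^*$.

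We use the following standard consequence of the Cartan decomposition. If $g_n\in G$ is unbounded, then after passing to a subsequence, normalized lifts of the $g_n$ converge to a nonzero endomorphism $T$ of $V$. There is then a proper parabolic subgroup $R$ so that $T$ induces a submersion of $X-\PP(\ker T)$ onto $X_R$. Similarly, the $g_n$ converge on a dense open subset of $X^*$ to a submersion onto $X_R^*$.

\subsection{Duals and Normals}\label{sub-normals}
For an open set $O\subset X$, put
\[ O^*=\{\xi\in X^*\mid Z_\xi\cap O=\emptyset\}. \]
This set is closed, since $hZ_\xi$ still meets $O$ for $h$ near the identity whenever $Z_\xi$ does. If $\Omega$ is a proper domain, then $\Omega^*$ has nonempty interior, and $\Aut(\Omega)$ is closed and acts properly on $\Omega$ \cite{Zi}. We say that $\xi\in\Omega^*$ \emph{touches} $y\in\partial\Omega$ if $y\in Z_\xi$.

A \emph{normal} to $\Omega$ at $y\in\partial\Omega$ is a nonzero covector $\nu=df_y\in\uu_y$, where $f$ is a smooth function near $y$ with $f(y)=0$ and $\{f>0\}\subset\Omega$. The nearest boundary point to any point of $\Omega$ has a normal, so points with normals are dense in $\partial\Omega$. A normal at $y$ annihilates the velocity of every smooth curve through $y$ that avoids $\Omega$. Conversely:

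\begin{theorem}[Bony \cite{Bo}]\label{thm-bony}
If a smooth vector field is annihilated by all normals to an open set, then its flow preserves that set.
\end{theorem}

So if $\q\subset\g$ denotes the span of all normals to $\Omega$ and $\h$ the Lie algebra of $\Aut(\Omega)$, then
\begin{equation}\label{eq-perp}
\h=\q^\perp .
\end{equation}

\section{Photons and Polar Spaces in Nagano Spaces}\label{sec-nagano}

In this section $X$ is a Nagano space. Then the root system is reduced, and $P$ is defined by a long simple root $\alpha$ that has coefficient $1$ in the highest root $\theta$. We put $m=\dim\g_\theta$ and let $k$ be the value of the highest weight of $V$ on $\theta^\vee$. An extreme weight takes the value $k$, $0$, or $-k$ on the coroot of any long root. The facts below are standard, and are checked by choosing a torus that normalizes the objects involved.

\subsection{Root Spaces and Photons}
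A \emph{root space} will mean a $G$-conjugate of $\g_\theta$. Root spaces form a compact family. Any two have the form $\g_\gamma,\g_{\gamma'}$ for some torus, so distinct ones meet trivially. They are \emph{opposite} if $\gamma'=-\gamma$, in which case they generate a copy of $\so(m+1,1)$. Otherwise they generate a nilpotent algebra.

For a root space $\eta$, pick $E\in\eta-\{0\}$, let $\Pi_\eta=E^k\in\mathrm{End}(V)$, and put
\[ X_\eta=\{x\mid\eta\subset\uu_x\},\qquad X^\eta=\{x\mid \eta\cap\p_x=0\},\qquad X^*_\eta=\{\xi\mid\eta\subset\uu_\xi\}. \]

\begin{enumerate}
\item[(N1)] We have $X^\eta=X-\PP(\ker\Pi_\eta)$, and $\Pi_\eta$ induces a submersion $\pi_\eta$ of $X^\eta$ onto $X_\eta$. Its fibers are the orbits of the unipotent radical of the normalizer of $\eta$, which centralizes $\eta$ and fixes $X_\eta$ pointwise. Dually, $\phi\mapsto\phi\circ\Pi_\eta$ induces a submersion of a dense open subset of $X^*$ onto $X_\eta^*$. Any nonempty open subset of $X_\eta^*$ spans the annihilator of $\ker\Pi_\eta$.
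\end{enumerate}

For $x\in X^\eta$, the set $\exp(\eta)x\cup\{\pi_\eta(x)\}$ is an $m$-sphere with a natural M\"obius structure, on which $\exp(\eta)$ acts by translations. These spheres are the \emph{photons} of $X$. Two points are \emph{adjacent} if they lie on a common photon.

\begin{enumerate}
\item[(N2)] The photons through $x$ are preserved by $\exp(\uu_x)$, and their tangent spaces span $T_xX$. A photon $\cP$ not contained in $Z_\xi$ meets $Z_\xi$ in exactly one point, which depends continuously on $\cP$.
\item[(N3)] Suppose $x$ is transverse to $\xi$ and adjacent to $y\in Z_\xi$. Then $\eta=\uu_y\cap\uu_\xi$ is a root space and $y=\pi_\eta(x)$. If a torus fixes $y$ and $\xi$, and $y$ has weight $\omega$, then $\eta=\g_\gamma$ for some $\gamma$ and $\xi$ is dual to the weight $\omega-k\gamma$.
\end{enumerate}

For (N3), note that $G$ is transitive on such triples, and that one of them is given by the weights $\omega-k\theta$ and $\omega$, with $\omega$ the highest weight, and the dual of $\omega-k\theta$.

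If $m=1$, then $\g_{\mathbb C}$ is simple, and $\p_{\mathbb C}$ is defined by a node with coefficient $1$ in its highest root. The corresponding fundamental representation is defined over $\R$, because it has an antilinear intertwiner that preserves the $\p$-invariant line. In this case we take it to be $V$, so that $k=1$.

\subsection{Symplecta}
Suppose now that $G$ has rank at least $2$ and $X$ is not a projective space. This says that $\alpha$ is orthogonal to $\theta$. Then $X_\eta$ is a Nagano space of positive dimension, whose photons are photons of $X$. Moreover $\alpha$ is the first node of a subdiagram of type $B_j$ ($j\geq2$) or $D_j$ ($j\geq3$). The submanifolds $\Sigma=X_R$ given by this subdiagram are the \emph{symplecta} of $X$. Every photon lies in one.

A symplecton is a polar space whose lines are the photons it contains (\cite{Ti}, Chapter 7; \cite{Sh}). For a line $\cL\subset\Sigma$, let $\cL^\perp$ be the set of points of $\Sigma$ adjacent to all points of $\cL$. We use the following properties.

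\begin{enumerate}
\item[(S1)] A point of $\Sigma$ is adjacent to one or to all points of each line. This defines a projection $\pi_\cL:\Sigma-\cL^\perp\to\cL$. A line that meets $\cL^\perp$ twice is contained in it.
\item[(S2)] Lines $\cL,\cM$ are \emph{opposite} if $\cM\cap\cL^\perp=\emptyset$. This relation is symmetric. For opposite lines, the \emph{perspectivities} $\pi_\cL|_\cM$ and $\pi_\cM|_\cL$ are mutually inverse M\"obius maps. The lines meeting both $\cL$ and $\cM$ sweep out a \emph{grid}. This is a subset identified with a product $\cP\times\cL$ whose fibers are lines, and in which two points are adjacent only if they share a coordinate.
\item[(S3)] If $X_\eta$ and $X^\eta$ both meet $\Sigma$, then $\cL=X_\eta\cap\Sigma$ is a line, $\Sigma-X^\eta=\cL^\perp$, and $\pi_\eta$ restricts to $\pi_\cL$. The group $\exp(\eta)$ preserves each grid $\cP\times\cL$ having $\cL$ as a fiber, and acts on it through the factor $\cP$.
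\item[(S4)] If $x\in X^\eta$, then each photon of $X_\eta$ through $\pi_\eta(x)$ lies in a symplecton containing $x$.
\item[(S5)] Let $x\in\Sigma-\cL^\perp$. There is an affine chart $T_2\oplus T_1\oplus T_0$ of $\Sigma$, centered at $x$, in which $T_2$ is the affine part of a line and $\pi_\cL$ is the projection to $T_0$, an affine chart of $\cL$. There is a linear isomorphism $\lambda:T_2\to T_0$ with the following property. For each rotation $\varrho\in\mathrm{SO}(T_0)$ there is a linear map $\mu:T_2\to T_1$ so that
\[ \cP_\epsilon=\{(t,\ \epsilon\mu t,\ \epsilon^2\varrho\lambda t)\mid t\in T_2\} \]
is the affine part of a line for every $\epsilon\geq0$.
\end{enumerate}

To check these, use the usual coordinates on $B_j$ or $D_j$. The fixed points of the torus are the $\pm e_i$, and the root $\pm e_a\pm e_b$ corresponds to the line through $\pm e_a$ and $\pm e_b$. Grids are the closed orbits of conjugates of the product of the commuting rank one groups of $e_1-e_2$ and $e_1+e_2$. In (S3), $\eta$ lies in the Lie algebra of $R$ and acts on $\Sigma$ as a long root space of the Levi factor. For (S4), the stabilizer of $(\eta,x)$ is transitive on the photons in question.

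In (S5) take $x=e_1$, $T_2=\g_{e_2-e_1}$, and $T_0=\g_{-e_1-e_2}$. A generic line through $x$ is a linear subspace that projects isomorphically to both $T_2$ and $T_0$. The lines $\cP_\epsilon$ are its images under the rotations and dilations in the rank one group of $e_1+e_2$.

\section{Proofs of the Main Theorems}\label{sec-proofs}

Until \S\ref{sub-deduction}, $X$ is as in Theorem \ref{thm-main} and $\Omega\subset X$ is a squeezed domain. We show that $X$ is a Nagano space in \S\ref{sub-limits}, and construct projections to faces in \S\ref{sub-supporting}. The cases $m=1$ and $m\geq2$ are treated in \S\ref{sub-real} and \S\ref{sub-higher}, and $\Omega$ is identified in \S\ref{sub-identify}.

\subsection{Reduction to Nagano Spaces}\label{sub-limits}
Definition \ref{def-squeezed} is used only through the next lemma.

\begin{lemma}[Limit Faces]\label{lem-limit}
For each $y\in\partial\Omega$ there is a proper parabolic subgroup $R$ so that:
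\begin{enumerate}
\item $y\in X_R$, and $\Ob$ contains a neighborhood of $y$ in $X_R$,
\item $\Omega^*$ contains a nonempty open subset of $X_R^*$,
\item If $\xi\in\Omega^*$ touches $y$, then $X_R\subset Z_\xi$.
\end{enumerate}
In particular, every boundary point is touched by a point of $\Omega^*$.
\end{lemma}

\begin{proof}
Take $g_n,o,O,K$ as in Definition \ref{def-squeezed}. No subsequence of $g_n$ converges, since along it we would have $g_n^{-1}y\to o$ and hence $y\in g_nO\subset\Omega$. Let $T$ and $R$ be as in \S\ref{sub-weights}.

If $[\phi]\in\Omega^*$, then $[\phi\circ g_n]\in O^*$. As $O^*$ is closed, $\phi\circ T$ is either zero or vanishes nowhere on $O$. The second alternative occurs for some $\phi$, because $\Omega^*$ spans $V^*$. So $T$ is defined on $O$, with $T(o)=y$ and $T(O)\subset\Ob$. This gives (1). If $[\phi]$ touches $y$, then the first alternative holds, which gives (3).

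The points of $X^*$ transverse to all of $K$ form a nonempty open set, which each $g_n$ maps into the closed set $\Omega^*$. Passing to the limit gives (2).
\end{proof}

\begin{lemma}[Tangency]\label{lem-tangency}
Let $\nu$ be a normal at $y$, and let $\xi\in\Omega^*$ touch $y$. Suppose a torus fixes both, with $y$ of weight $\omega$ and $\xi$ dual to the weight $\omega'$. Then $\nu$ lies in the sum of the $\g_\gamma$ with $\gamma$ proportional to $\omega-\omega'$.
\end{lemma}

\begin{proof}
We have $\omega\ne\omega'$ since $y\in Z_\xi$. Let $\gamma$ be a root not proportional to $\omega-\omega'$, and let $Y\in\g_{-\gamma}$. The curve $\exp(tY)y$ involves only the weights $\omega-j\gamma$, so it lies in $Z_\xi$ and avoids $\Omega$. Hence $\langle\nu,Y\rangle=0$.
\end{proof}

\begin{proposition}[Abelian Radical]\label{prop-nagano}
$X$ is a Nagano space.
\end{proposition}

\begin{proof}
We first find a normal $\nu\in\uu_y$ that is not in $[\uu_y,\uu_y]$. The annihilators of the subspaces $[\uu_x,\uu_x]$ form a $G$-invariant distribution on $X$. Identify an affine chart containing $\Ob$ with the unipotent radical of an opposite parabolic subgroup. The distribution is then spanned by left-invariant vector fields that generate the Lie algebra of this group. If all normals annihilated these fields, Theorem \ref{thm-bony} would make $\Omega$ the whole chart. So $\nu$ exists.

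Apply Lemma \ref{lem-limit} at $y$. Choose a minimal parabolic subgroup $P_0\subset R\cap P_y$, a point $\xi$ in the open set of (2), and a torus in $P_0$ fixing $\xi$. For $b\in P_0$ near the identity, $b\xi$ lies in $\Omega^*$ and touches $y=by$. By Lemma \ref{lem-tangency}, all of the vectors $\Ad(b^{-1})\nu$ lie in the sum of the $\g_\gamma$ with $\gamma$ proportional to $\omega-\omega'$. Hence so does the $\p_0$-submodule $W\subset\uu_y$ generated by $\nu$.

As $W$ is invariant under the torus, it contains a nonzero $Y\in\g_\gamma$ with $\g_\gamma\not\subset[\uu_y,\uu_y]$. Then $W\subset\g_\gamma\oplus\g_{2\gamma}$. Recall that the centralizer of the nilradical of $\p_0$ in $\g$ is $\g_\theta$.

Suppose $\gamma\neq\theta$. Then $[\g_\beta,Y]\ne0$ for some simple root $\beta$, and necessarily $\beta=\gamma$. The nonzero subspace $[\g_\beta,Y]\subset W\cap\g_{2\gamma}$ is centralized by the nilradical of $\p_0$. So $\theta=2\beta$, and $G$ has rank one, contrary to hypothesis. Therefore $\gamma=\theta$. Thus $\g_\theta\not\subset[\uu_y,\uu_y]$, and $\uu_y$ is abelian.
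\end{proof}

\subsection{Supporting Root Spaces}\label{sub-supporting}

\begin{definition}\label{def-supporting}
A root space $\eta$ is {\rm supporting} if:
\begin{enumerate}
\item $\Omega\subset X^\eta$ and $\pi_\eta(\Omega)\subset\Ob$,
\item For each $[\phi]\in\Omega^*$, the functional $\phi\circ\Pi_\eta$ is zero or defines a point of $\Omega^*$.
\end{enumerate}
\end{definition}

Condition (2) is closed. It implies that $\Omega^*$ contains a nonempty open subset of $X_\eta^*$, and so that $\Omega\subset X^\eta$. It follows that a limit of supporting root spaces is supporting.

\begin{lemma}[Visible Faces]\label{lem-visible}
Let $y\in\partial\Omega$ be adjacent to a point of $\Omega$. Then there is $\xi\in\Omega^*$ touching $y$ so that the root space $\eta=\uu_y\cap\uu_\xi$ has these properties:
\begin{enumerate}
\item $\Ob$ contains a neighborhood of $y$ in $X_\eta$,
\item $\Omega^*$ contains a neighborhood of $\xi$ in $X_\eta^*$,
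\item If $[\phi]\in\Omega^*$ touches $y$, then $\phi\circ\Pi_\eta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $R$ as in Lemma \ref{lem-limit}, and $\xi$ in the open set given by part (2) of that lemma. By (N3), $\eta$ is a root space. It suffices to show that $X_\eta\subset X_R$ and $X_\eta^*\subset X_R^*$.

Choose a torus fixing $\xi$ inside a minimal parabolic subgroup of $R\cap P_y$, and let $\lambda$ define $R$ as in \S\ref{sub-weights}. By (N3), $\eta=\g_\gamma$, the point $y$ has weight $\omega$, and $\xi$ is dual to $\omega-k\gamma$. So among the weights of $V$, the value on $\lambda$ is largest at $\omega$ and smallest at $\omega-k\gamma$.

Let $\mu$ be a weight of the image of $\Pi_\eta$. Then $\mu-k\gamma$ is a weight of $V$, so $(\mu-k\gamma)(\lambda)\geq(\omega-k\gamma)(\lambda)$. This forces $\mu(\lambda)=\omega(\lambda)$. Hence $\mu(\lambda)$ is maximal and $(\mu-k\gamma)(\lambda)$ is minimal, which gives the two inclusions.
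\end{proof}

\begin{proposition}[Projection to Faces]\label{prop-projection}
Every normal lies in a supporting root space.
\end{proposition}

\begin{proof}
Let $\nu$ be a normal at $y$. By (N2), some photon through $y$ is not tangent to $\ker\nu$, so $y$ is adjacent to a point $x\in\Omega$. If $\xi\in\Omega^*$ touches $y$, then by (N3) and Lemma \ref{lem-tangency} the root space $\uu_y\cap\uu_\xi$ contains $\nu$. Distinct root spaces meet trivially, so this root space $\eta$ does not depend on $\xi$. Thus $y=\pi_\eta(x)$, and
\begin{equation}\label{eq-unique}
\text{every $\xi\in\Omega^*$ that touches $y$ lies in $X_\eta^*$.}
\end{equation}
By Lemma \ref{lem-visible} at $y$, the set $\Omega^*$ contains a nonempty open subset of $X_\eta^*$. In particular $\Omega\subset X^\eta$.

Let $\Omega'$ be the set of $x'\in\Omega$ with $\pi_\eta(x')\in\Ob$. It is closed in $\Omega$ and contains $x$. Take $x'\in\Omega'$. The point $y'=\pi_\eta(x')$ is not in $X^\eta$, so it lies in $\partial\Omega$, and it is adjacent to $x'$. Let $\xi'$ and $\eta'$ be given by Lemma \ref{lem-visible} at $y'$.

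\textbf{Claim.} $\eta'=\eta$.

Every point of $\Omega^*\cap X_\eta^*$ touches $y'$. By Lemma \ref{lem-visible}(3) and (N1), this gives $\Pi_\eta\Pi_{\eta'}=0$. Both $\eta$ and $\eta'$ lie in the abelian algebra $\uu_{y'}$, so $\Pi_{\eta'}\Pi_\eta=0$ as well. The functional defining $\xi'$ factors through $\Pi_{\eta'}$, so it vanishes on $X_\eta$. Hence $\xi'$ touches $y$, and $\xi'\in X_\eta^*$ by \eqref{eq-unique}. Then $\eta\subset\uu_{y'}\cap\uu_{\xi'}=\eta'$, which proves the claim.

By Lemma \ref{lem-visible}(1), $\Omega'$ is open, so $\Omega'=\Omega$. Finally, let $[\phi]\in\Omega^*$. If $\phi\circ\Pi_\eta$ vanishes at some $x'\in\Omega$, then $[\phi]$ touches $\pi_\eta(x')$, and $\phi\circ\Pi_\eta=0$ by the claim and Lemma \ref{lem-visible}(3). So $\eta$ is supporting.
\end{proof}

Let $\Lambda$ be the closure of the set of root spaces that contain a normal. Every $\eta\in\Lambda$ is supporting and meets $\q$ nontrivially. Since points with normals are dense in $\partial\Omega$, every boundary point lies in $X_\eta$ for some $\eta\in\Lambda$.

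We record one way to find opposite elements of $\Lambda$. Let $\cP$ be a photon through $x\in\Omega$. Since $\cP\not\subset\Ob$, the set $\Omega\cap\cP$ has two distinct boundary points $t_1,t_2$ in $\cP$. Choose $\eta_i\in\Lambda$ with $t_i\in X_{\eta_i}$. By (N2), $\eta_i$ preserves $\cP$, and since $x\in X^{\eta_i}$ it acts by the translations fixing $t_i$. Hence
\begin{equation}\label{eq-chord}
\text{$\eta_1$ and $\eta_2$ are opposite, and generate the M\"obius algebra of $\cP$.}
\end{equation}

The next two subsections prove the following proposition.

\begin{proposition}[Brackets]\label{prop-brackets}
We have $[\q,\q]\subset\h$. For each $x\in\Omega$, the space $T_xX$ is spanned by the values at $x$ of $\R$-diagonalizable elements of $\h$.
\end{proposition}

\subsection{One-Dimensional Photons}\label{sub-real}
Suppose $m=1$, so that $k=1$. Scale the Killing form so that $[E,[E,Y]]=-2\langle E,Y\rangle E$ for all $E$ in a root space and $Y\in\g$. Since $E^2=0$ on $V$, this reads
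\begin{equation}\label{eq-extremal}
EYE=\langle E,Y\rangle E\quad\text{in }\mathrm{End}(V).
\end{equation}

Choose $[\phi_0]$ transverse to all of $\Ob$. The vectors $v$ with $[v]\in\Omega$ and $\phi_0(v)>0$ generate a closed convex cone $C\subset V$, which has nonempty interior and contains no line. Let $E$ span a supporting root space. Then $\phi_0(Ev)\ne0$ for all such $v$, and $[Ev]\in\Ob$. As $\Omega$ is connected, one of $\pm E$ preserves $C$.

\begin{proof}[Proof of Proposition \ref{prop-brackets} for $m=1$]
Let $E_1,E_2,E_3$ be normals, with signs changed so that they preserve $C$. By \eqref{eq-perp}, the first assertion says that $c=\langle E_1,[E_2,E_3]\rangle$ is zero. Suppose not. Exchanging $E_2$ and $E_3$ if needed, we may assume $c>0$. By \eqref{eq-extremal}, each $\langle E_i,E_j\rangle$ is nonnegative. Put
\[ b=\langle E_1,E_2\rangle\langle E_2,E_3\rangle\langle E_3,E_1\rangle\geq0,\qquad \delta=\sqrt{c^2+4b}>0. \]

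The operators $S=E_1E_2E_3$ and $S'=E_1E_3E_2$ preserve $C$ and have image in $W=E_1V$. By \eqref{eq-extremal}, their restrictions to $W$ satisfy $S-S'=c$ and $SS'=b$. So $S'|_W$ is annihilated by $t^2+ct-b$, whose roots are $(\pm\delta-c)/2$. The negative root has the larger modulus. By the Perron--Frobenius theorem for cones \cite{Bi}, the spectral radius of $S'$ is an eigenvalue of $S'$. So the negative root does not occur. Hence $S+S'=\delta$ on $W$, and
\begin{equation}\label{eq-trace}
\tr_V(E_1E_2E_3+E_1E_3E_2)=\delta\dim W\neq0 .
\end{equation}

The left side is a symmetric invariant trilinear form on $\g_{\mathbb C}$. Such forms vanish outside type $A$. So $\g_{\mathbb C}=\mathfrak{sl}(d,\mathbb C)$ and $V_{\mathbb C}=\bigwedge^p\mathbb C^d$, where $2\le p\le d-2$ because $X$ is not a projective space.

The $E_i$ have rank one on $\mathbb C^d$, and $\langle\cdot,\cdot\rangle$ is the trace form of $\mathbb C^d$. So the traces $s,s'$ of $E_1E_2E_3$ and $E_1E_3E_2$ on $\mathbb C^d$ satisfy $s-s'=c$ and $ss'=b$, whence $|s+s'|=\delta$. Invariant cubic forms on $\mathfrak{sl}(d,\mathbb C)$ are proportional. Restricting to $\mathfrak{sl}(3,\mathbb C)$ shows that the left side of \eqref{eq-trace} equals
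\[ \left(\tbinom{d-3}{p-1}-\tbinom{d-3}{p-2}\right)(s+s'),\qquad\text{while}\qquad\dim W=\tbinom{d-3}{p-1}+\tbinom{d-3}{p-2}. \]
Both binomial coefficients are positive, which contradicts \eqref{eq-trace}. So $[\q,\q]\subset\h$.

Now let $\cP$ be a photon through $x$, and take $\eta_1,\eta_2\subset\q$ as in \eqref{eq-chord}. The line $[\eta_1,\eta_2]\subset\h$ is spanned by a coroot, whose only zeros on $\cP$ are $t_1$ and $t_2$. So its value at $x$ spans $T_x\cP$. The second assertion follows from (N2).
\end{proof}

\subsection{Higher-Dimensional Photons}\label{sub-higher}
Suppose $m\geq2$.

\subsubsection{Boundary Lines}
Fix a symplecton $\Sigma$ that meets $\Omega$. A \emph{boundary line} is a nonempty set of the form $X_\eta\cap\Sigma$ with $\eta\in\Lambda$. It is a line by (S3), and every point of $\partial\Omega\cap\Sigma$ lies on one.

For a boundary line $\cL$, let $I_\cL\subset\cL$ be the complement of the closure of the set of points $\cL\cap Z_\xi$, where $\xi\in\Omega^*$ and $\cL\not\subset Z_\xi$. Thus
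\begin{equation}\label{eq-hurwitz}
\text{if $\xi\in\Omega^*$ and $Z_\xi$ meets $I_\cL$, then $\cL\subset Z_\xi$.}
\end{equation}
Since $\Omega^*$ has nonempty interior, $I_\cL$ is not dense in $\cL$.

\begin{lemma}[Boundary Line Basics]\label{lem-basics}
Let $\cL=X_\eta\cap\Sigma$ and $\cM$ be boundary lines.
\begin{enumerate}
\item $\cL^\perp\cap\Omega=\emptyset$ and $\pi_\eta(\Omega)\cap\cL\subset I_\cL$.
\item If $\cL$ and $\cM$ are opposite, then $\pi_\cL(I_\cM)=I_\cL$.
\item If some $t\in\cM-\cL^\perp$ has $\pi_\cL(t)\in I_\cL$, then $\cL$ and $\cM$ are opposite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim is $\Omega\subset X^\eta$. If $[\phi]\in\Omega^*$ vanishes at a point of $\pi_\eta(\Omega)$, then $\phi\circ\Pi_\eta=0$ by Definition \ref{def-supporting}(2), so $\phi$ vanishes on $\cL$. The second claim follows because $\pi_\eta(\Omega)$ is open in $X_\eta$.

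(2) Suppose $[\phi]\in\Omega^*$ vanishes at exactly one point of $\cL$. Then $[\phi\circ\Pi_\eta]\in\Omega^*$ vanishes at exactly the corresponding point of $\cM$. The same holds with $\cL$ and $\cM$ exchanged.

(3) Suppose that $\cM$ contains a point $s\in\cL^\perp$. Then $w=\pi_\cL(t)$ is adjacent to both $s$ and $t$, so $w\in\cM^\perp$. Since $t\notin\cL^\perp$, some $w'\in\cL$ is not in $\cM^\perp$. Write $\cM=X_\zeta\cap\Sigma$ with $\zeta\in\Lambda$, so that $w'\in X^\zeta$ and $w\notin X^\zeta$. As $\Omega^*$ contains a nonempty open subset of $X_\zeta^*$, there is $\xi\in\Omega^*\cap X_\zeta^*$ transverse to $w'$. But $w\in Z_\xi\cap I_\cL$, contradicting \eqref{eq-hurwitz}.
\end{proof}

We note a special case of (3). Suppose a line $\cP$ contains a point $x\in\Omega$, and boundary lines $\cL_1,\cL_2$ meet $\cP$ at distinct points $t_1,t_2$. Then $\cP\cap\cL_1^\perp=\{t_1\}$ by (S1), and $\pi_{\cL_1}(t_2)=t_1=\pi_{\cL_1}(x)\in I_{\cL_1}$. So
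\begin{equation}\label{eq-opposite}
\text{$\cL_1$ and $\cL_2$ are opposite.}
\end{equation}

\subsubsection{Roundness}

\begin{lemma}[Faces are Round]\label{lem-round-faces}
For every boundary line $\cL$, the set $I_\cL$ is an open round ball.
\end{lemma}

\begin{proof}
Let $\cH$ be the group of M\"obius transformations of $\cL$ that preserve $I_\cL$. As $I_\cL$ is open and not dense, $\cH$ acts properly on it. Let $f$ be a smooth $\cH$-invariant function on $I_\cL$, and let $x\in\Omega\cap\Sigma$. We show that $df=0$ at $\pi_\cL(x)$.

Use the chart of (S5), in which $x=0$. The open set $\Omega\cap T_2$ is nonempty and not dense in $T_2$. Since $m\geq2$, it has two distinct boundary points $t_1,t_2\in T_2$. Fix a rotation $\varrho$ and consider the lines $\cP_\epsilon$, parametrized by $T_2$.

Some $\xi\in\Omega^*$ touches $t_i$, and $\cP_\epsilon\cap Z_\xi$ tends to $t_i$ as $\epsilon\to0$. On the other hand, each point of $\Omega\cap T_2$ is a limit of points of $\Omega\cap\cP_\epsilon$. So there are points $y_i\in\partial\Omega\cap\cP_\epsilon$ whose parameters $t_i(\epsilon)$ tend to $t_i$. Let $\cM_i$ be a boundary line through $y_i$.

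For small $\epsilon>0$, the point $\pi_\cL(y_i)=\epsilon^2\varrho\lambda t_i(\epsilon)$ lies in $I_\cL$. So $\cM_1$ and $\cM_2$ are opposite to $\cL$ by Lemma \ref{lem-basics}(3), and to each other by \eqref{eq-opposite}. By Lemma \ref{lem-basics}(2), the composite of perspectivities
\[ \cL\to\cM_1\to\cM_2\to\cL \]
lies in $\cH$. It sends $\pi_\cL(y_1)\mapsto y_1\mapsto y_2\mapsto\pi_\cL(y_2)$. Therefore
\[ f\big(\epsilon^2\varrho\lambda t_1(\epsilon)\big)=f\big(\epsilon^2\varrho\lambda t_2(\epsilon)\big). \]
Dividing the difference by $\epsilon^2$ and letting $\epsilon\to0$ gives $df_0(\varrho\lambda(t_1-t_2))=0$. This holds for all $\varrho\in\mathrm{SO}(m)$, so $df_0=0$.

Thus every smooth invariant function is locally constant on the open set $\pi_\cL(\Omega\cap\Sigma)$. Such functions separate the orbits of a proper action, so the identity component of $\cH$ has an open orbit in $I_\cL$. By Lemma \ref{lem-mobius}, this orbit is a round ball, and the complementary open ball is also an orbit. As $I_\cL$ is invariant, open, and not dense, it equals the first ball.
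\end{proof}

\begin{proposition}[Photons are Round]\label{prop-round}
Let $\cP$ be a line of $\Sigma$ that meets $\Omega$. Then $\Omega\cap\cP$ is a round ball. If a boundary line $\cL$ meets $\cP$, then both are fibers of a grid $\cP\times\cL$ that meets $\Omega$ in $(\Omega\cap\cP)\times I_\cL$.
\end{proposition}

\begin{proof}
Let $D$ be a component of $\Omega\cap\cP$ and $x\in D$. Choose boundary lines $\cL_1,\cL_2$ meeting $\cP$ at distinct points $t_1,t_2$, with $\cL_1=\cL$ if $\cL$ is given. They are opposite by \eqref{eq-opposite}, so they are fibers $\{t_i\}\times\cL$ of a grid $\cP\times\cL$.

Write $x=(p,w_0)$, so that our line is the fiber $\cP\times\{w_0\}$. By Lemmas \ref{lem-basics} and \ref{lem-round-faces}, $I_{\cL_i}=\{t_i\}\times B$ for a round ball $B$, and the points of $\Omega$ in the grid lie in $\cP\times B$.

\textbf{Claim 1.} \emph{Suppose that $\cP\times\{w\}$ meets $\Omega$ and $(t,w)\in\partial\Omega$. Then there is a boundary line $\cM$ through $(t,w)$ with $\{t\}\times\cL\subset\cM^\perp$. For each $z\ne t$, the map $h_z=\pi_\cM(z,\cdot):\cL\to\cM$ is a bijection taking $B$ to $I_\cM$.}

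If $t=t_i$, take $\cM=\cL_i$. Otherwise let $\cM$ be any boundary line through $(t,w)$. Since $\cM^\perp$ misses $\Omega$, it meets $\cP\times\{w\}$ only at $(t,w)$. For $z\neq t$, the only point of $\{z\}\times\cL$ adjacent to $(t,w)$ is $(z,w)$. So $\{z\}\times\cL$ is opposite to $\cM$, and $h_z$ is a M\"obius map with $h_z(w)=(t,w)$.

By Lemma \ref{lem-basics}(2), both $h_{t_1}$ and $h_{t_2}$ take $B$ to $I_\cM$. So $h_{t_1}^{-1}h_{t_2}$ preserves $B$ and fixes $w\in B$. It therefore also fixes the reflection $w^\dagger$ of $w$ in $\partial B$.

The point $s=h_{t_1}(w^\dagger)=h_{t_2}(w^\dagger)$ of $\cM$ is adjacent to two points of $\cP\times\{w^\dagger\}$, and hence to $(t,w^\dagger)$. So $(t,w^\dagger)$ is adjacent to the distinct points $s$ and $(t,w)$ of $\cM$, and lies in $\cM^\perp$. By (S1), $\{t\}\times\cL\subset\cM^\perp$.

Finally, for any $w'$ and $z\neq t$, the point $h_z(w')$ is adjacent to $(z,w')$ and $(t,w')$, and so to all of $\cP\times\{w'\}$. Hence $h_z$ does not depend on $z$. This proves Claim 1.

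\textbf{Claim 2.} \emph{For every $w\in B$, the set $D\times\{w\}$ is a component of $\Omega\cap(\cP\times\{w\})$.}

Let $D'\subset B$ be the component of $\{w\mid(p,w)\in\Omega\}$ containing $w_0$. For $w\in D'$, let $D_w$ be the component of $\{z\mid(z,w)\in\Omega\}$ containing $p$. By Claim 1, $\partial D_w\times\cL$ misses $\Omega$. So $D_{w'}\subset D_w$ for all $w,w'\in D'$, and each $D_w$ equals $D$. It remains to show that $D'=B$.

Let $w''\in\partial D'$, and let $\xi\in\Omega^*$ touch $(p,w'')$. Then $Z_\xi$ contains $\cP\times\{w''\}$. Indeed, otherwise by (N2) it would meet $\cP\times\{w\}$ near $(p,w'')$ for $w\in D'$ near $w''$, and so meet $D\times D'\subset\Omega$.

If $w''\in B$, then \eqref{eq-hurwitz} gives $\cL_1\cup\cL_2\subset Z_\xi$. So $Z_\xi$ meets $\cP\times\{w_0\}$ twice, and contains $x$ by (N2). This is impossible. Hence $\partial D'\cap B=\emptyset$, which proves Claim 2.

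Now fix $w''\in\partial B$ and a boundary line $\cM''$ through $(p,w'')\in\partial\Omega$. The only point of $\cP\times\{w_0\}$ adjacent to $(p,w'')$ is $x\in\Omega$. So $\cP\times\{w_0\}$ is opposite to $\cM''$. The perspectivity $f:\cP\to\cM''$ is a M\"obius map with
\[ f(\Omega\cap\cP)\subset I_{\cM''}\qquad\text{and}\qquad f(p)=(p,w''). \]

Suppose that $f(t)\in I_{\cM''}$ for some $t\in\partial D$. Let $\cM$ be the line through $(t,w_0)$ given by Claim 1. By Lemma \ref{lem-basics}(3), $\cM$ is opposite to $\cM''$. By Lemma \ref{lem-basics}(2), $\pi_\cM$ then takes the point $(p,w'')\in I_{\cM''}$ into $I_\cM$. This contradicts Claim 1, because $w''\notin B$.

So $f(D)$ is open and closed in $I_{\cM''}$, and equals it. Hence $\Omega\cap\cP=D$ is a round ball. This applies to every line that meets $\Omega$, so such lines meet $\Omega$ in connected sets. The statement on grids now follows from Claim 2.
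\end{proof}

\subsubsection{Unipotent Automorphisms}
We now let the symplecton vary. By Proposition \ref{prop-round}, every photon that meets $\Omega$ does so in a round ball.

\begin{lemma}[Translations]\label{lem-translations}
For each $\eta\in\Lambda$, the algebra $\h$ contains a hyperplane $\eta^0$ of $\eta$.
\end{lemma}

\begin{proof}
The conclusion is a closed condition, so we may assume that $\eta$ contains a normal $\nu$ at a point $y$. The proof of Proposition \ref{prop-projection} shows $y\in\pi_\eta(\Omega)$. For $x\in\Omega$, let $\cP_x$ be the photon through $x$ and $\pi_\eta(x)$, and put
\[ D_x=\{N\in\eta\mid\exp(N)x\in\Omega\}. \]

Suppose first that $\pi_\eta(x)=y$. The Killing form pairs $\eta$ nondegenerately with $T_y\cP_x$, so $\nu$ restricts to a normal of the ball $\Omega\cap\cP_x$ at $y$. Hence $D_x$ is a half-space, and the direction $\eta^0$ of its boundary is determined by $\ker\nu\cap T_y\cP_x$. The unipotent group in (N1) is transitive on $\pi_\eta^{-1}(y)$, and it fixes $y$ and every element of $\eta$, including $\nu$. So $\eta^0$ is the same for all such $x$.

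Call $w\in\pi_\eta(\Omega)$ \emph{good} if $D_x$ is a half-space with boundary parallel to $\eta^0$ for every $x\in\Omega$ over $w$. We have shown that $y$ is good. Suppose that $w,w'\in\pi_\eta(\Omega)$ lie on a photon $\cL\subset X_\eta$, that $w'$ is good, and that $x\in\Omega$ lies over $w$.

By (S4), some symplecton contains $x$ and $\cL$. In it, $\cL$ is a boundary line meeting $\cP_x$, and $w'\in I_\cL$ by Lemma \ref{lem-basics}(1). The grid of Proposition \ref{prop-round} and (S3) give a point $x'\in\Omega$ over $w'$ with $D_{x'}=D_x$. So $w$ is good.

The set $\pi_\eta(\Omega)$ is open and connected in $X_\eta$, and the tangent spaces of photons span the tangent spaces of $X_\eta$. So any two of its points are joined by a chain of adjacent points of $\pi_\eta(\Omega)$, and all of them are good. Therefore $\exp(\eta^0)$ preserves $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-brackets} for $m\geq2$]
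Let $\eta_1,\eta_2\in\Lambda$ be opposite, and let $\mathfrak s\cong\so(m+1,1)$ be the algebra they generate. We first show that $\h$ contains a subalgebra $\mathfrak s_0\cong\so(m,1)$ of $\mathfrak s$.

Take $y_1\in\Ob\cap X_{\eta_1}$ and $y_2=\pi_{\eta_2}(y_1)\in\Ob$. Then $\mathfrak s$ is the M\"obius algebra of the photon $\cP$ through these points. Put $y_1$ at infinity and $y_2$ at the origin of $\cP$. The closures of the orbits $\exp(\eta_1^0)y_2$ and $\exp(\eta_2^0)y_1$ are linear hyperplanes contained in $\Ob$. They coincide, since otherwise the $\eta_1^0$-translates of the second would fill $\cP$. So $\eta_1^0$ and $\eta_2^0$ generate the stabilizer $\mathfrak s_0$ of this hyperplane.

In the situation of \eqref{eq-chord}, $\mathfrak s_0$ preserves the ball $\Omega\cap\cP$, and so is its full stabilizer. It is transitive on this ball and is spanned by $\R$-diagonalizable elements. With (N2), this proves the second assertion.

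For the first, let $\nu_i\in\eta_i$ ($i=1,2$) be normals, with $\eta_i=\g_{\gamma_i}$ for a common torus. We show that $[\nu_1,\nu_2]\in\h$.

If $\eta_1$ and $\eta_2$ are opposite, then $\nu_1$ and $\nu_2$ lie in $\mathfrak s\cap\mathfrak s_0^\perp$ by \eqref{eq-perp}. As $(\mathfrak s,\mathfrak s_0)$ is a symmetric pair, $[\nu_1,\nu_2]\in\mathfrak s_0\subset\h$.

Otherwise the bracket vanishes unless the sum of the long roots $\gamma_1,\gamma_2$ is a root. Since $m\ge2$, this happens only if $G$ is complex, $\mathrm{PSL}(d,\mathbb H)$, or $E_{6(-26)}$. The last group is excluded, because its Nagano spaces are octonionic projective planes.

Suppose $G$ is complex. By \eqref{eq-chord}, each $\eta_i$ is opposite to some element of $\Lambda$. For this pair we have $\mathfrak s\cap\mathfrak s_0^\perp=\sqrt{-1}\,\mathfrak s_0$, so $\nu_i\in\sqrt{-1}\,\h$. Hence $[\nu_1,\nu_2]\in\h$.

Suppose $G=\mathrm{PSL}(d,\mathbb H)$. The bracket $\g_{\gamma_1}\times\g_{\gamma_2}\to\g_{\gamma_1+\gamma_2}$ is multiplication of quaternions. The product of two real hyperplanes of $\mathbb H$, which we may write as $a\,\mathrm{Im}\,\mathbb H$ and $\mathrm{Im}\,\mathbb H\,b$, spans $\mathbb H$. So $[\nu_1,\nu_2]\in[\eta_1^0,\eta_2^0]\subset\h$.
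\end{proof}

\subsection{Identifying the Domain}\label{sub-identify}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Proposition \ref{prop-nagano}, $X$ is a Nagano space. By Proposition \ref{prop-brackets}, the identity component $H$ of $\Aut(\Omega)$ has open orbits in $\Omega$, so it is transitive. We also have $[\q,\q]\subset\h$, and $[\h,\q]\subset\q$ by \eqref{eq-perp}.

\textbf{Claim.} $\mathfrak r=\h\cap\q$ is zero.

Note that $\mathfrak r=(\h+\q)^\perp$ is isotropic and is normalized by $\h+\q$. If $\mathfrak r\neq0$, its normalizer $\mathfrak n$ is a proper algebraic subalgebra with $0\ne\mathfrak n^\perp\subset\mathfrak r\subset\mathfrak n$. The Killing form of $\g$ is nondegenerate on reductive algebraic subalgebras, so $\mathfrak n$ has a nontrivial unipotent radical. By the Borel--Tits theorem \cite{BT}, $\mathfrak n$ then lies in a proper parabolic subalgebra $\p'$.

So $\h\supset\mathfrak r\supset(\p')^\perp$, and $\h$ contains a root space $\zeta$. For $x\in\Omega\cap X^\zeta$, the photon $\overline{\exp(\zeta)x}$ then lies in $\Ob$. This is impossible by (N2), since $\Ob$ lies in an affine chart. The claim follows.

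Therefore $\g=\h\oplus\q$, and the map $\sigma$ equal to $1$ on $\h$ and $-1$ on $\q$ is an automorphism of $\g$. Fix $x\in\Omega$. Transitivity gives $\q\cap\uu_x=(\h+\p_x)^\perp=0$. The action on $\Omega$ is proper, so the Killing form is negative definite on $\h_x=\h\cap\p_x$.

Let $Y\in\uu_x\cap\sigma\p_x$. Then $Y+\sigma Y$ lies in $\h_x$, and it is isotropic because $\uu_x=\p_x^\perp$. So it vanishes, and $Y\in\q\cap\uu_x=0$. Hence $\p_x$ and $\sigma\p_x$ are opposite. They define a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$, with $\g_1=\uu_x$, that $\sigma$ reverses. Accordingly
\[ \h=\h_x\oplus\m,\qquad\h_x=\h\cap\g_0,\qquad\m=\{Y+\sigma Y\mid Y\in\uu_x\}. \]

The involution equal to $(-1)^j$ on $\g_j$ commutes with $\sigma$. Choose a Cartan involution $\tau$ commuting with both. It is the identity on $\h_x$, and it splits $\m$ into eigenspaces $\m^\pm$. As $[\m,\m]\subset\h_x$, we have $[\m^+,\m^-]=0$. So $\mathfrak j=\m^++[\m^+,\m^+]$ is an ideal of $\h$ that is fixed pointwise by $\tau$.

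Let $Y\in\h$ be $\R$-diagonalizable, and let $Y'$ be its orthogonal projection to $\mathfrak j$. Then $Y'$ commutes with $Y$ and has imaginary eigenvalues. So $\langle Y',Y'\rangle=\langle Y,Y'\rangle=0$, and $Y'=0$. By Proposition \ref{prop-brackets}, such elements $Y$ span $\h$ together with $\h_x$. Since also $\m^+\perp\h_x$, we conclude that $\m^+=0$.

Finally, $\tau$ preserves the center of $\g_0$, so it negates the grading element, which is $\R$-diagonalizable. So $\tau$ exchanges $\g_1$ and $\g_{-1}$. As $\tau=-1$ on $\m$, it follows that $\m=\{Y-\tau Y\mid Y\in\uu_x\}$. The Cartan decomposition of $H$ now gives $\Omega=Hx=\exp(\m)x$, which is \eqref{eq-standard}.
\end{proof}

\subsection{Deduction of Results}\label{sub-deduction}

\begin{proof}[Proof of Theorem \ref{thm-dichotomy}]
Theorem \ref{thm-main} is $(1)\Rightarrow(2)$. A proper almost-homogeneous domain is squeezed, with $O=\Omega$ and $K=\Ob$, so $(2)\Rightarrow(3)\Rightarrow(4)$. It remains to give a non-standard proper quasi-homogeneous domain when (1) fails.

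In $\RP^n$ and in the conformal sphere $S^n$, for $n\geq2$, non-standard divisible domains are obtained by bending hyperbolic manifolds \cite{JM,Be}.

The remaining rank one boundaries are one-point compactifications of non-abelian nilpotent groups $N$, and are not Nagano spaces. Let $\ell:N\to\R$ be a nontrivial continuous homomorphism. The domain $\{\ell>0\}$ is not dense, so it is proper. It is homogeneous under the group generated by $\ker\ell$ and the dilations.

In $\K\PP^n$ with $\K\ne\R$ and $n\geq2$, let $Q$ be a positive definite real quadratic form on $\K^{n-1}$ that is not a multiple of $|a_1|^2$ on the first coordinate axis. Consider
\[ \{(a,z)\in\K^{n-1}\times\K\mid\mathrm{Re}\,z>Q(a)\}. \]
Its closure misses the hyperplane $z=-1$, so it is proper. Every real linear form on $\K^{n-1}$ has the form $\mathrm{Re}(b\cdot a)$. So the domain is homogeneous under maps $(a,z)\mapsto(a+a_0,z+b\cdot a+c)$ and dilations $(a,z)\mapsto(sa,s^2z)$. It meets a $\K$-line in the hyperplane $z=1$ in an ellipsoid that is not round, so it is not standard.
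\end{proof}

Corollary \ref{cor-grassmannian} is Theorem \ref{thm-main} for Grassmannians.

\begin{proof}[Proof of Corollary \ref{cor-leaves}]
The structure is given by foliation boxes $U_i$ and continuous maps $\varphi_i:U_i\to X$ that embed plaques as open sets. The transitions are continuous maps to $G$ that are locally constant along leaves. For $u\in U_i$, let $\Omega_{u,i}$ be the image of the developing map of the leaf through $u$ that extends $\varphi_i$. Following leafwise paths shows that for compact $K\subset X$, the set $\{u\in U_i\mid\Omega_{u,i}\subset K\}$ is closed in $U_i$.

There are countably many compact sets $K$, each in an affine chart, so that every proper domain lies in one of them. By the Baire category theorem, one of the corresponding closed sets has nonempty interior. Every leaf meets this interior. So each point of $M$ has a neighborhood on which the domains $\Omega_{u,i}$ lie in a fixed compact subset of an affine chart. After shrinking the neighborhood, they also contain a ball of fixed radius about $\varphi_i(u)$.

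Let $\Omega$ be the developed image of a leaf and $x_n\in\Omega$ a sequence tending to $y\in\partial\Omega$. Each pointed domain $(\Omega,x_n)$ is $G$-equivalent to some $(\Omega_{u_n,i},\varphi_i(u_n))$. Pass to a subsequence along which $u_n$ converges in $M$. The bounds above then give the data of Definition \ref{def-squeezed} at $y$. So $\Omega$ is squeezed, and Theorem \ref{thm-main} applies.
\end{proof}

\appendix
\section{Homogeneous Domains in Spheres}

The following fact is classical (see \cite{Ki}). We include a rescaling proof.

\begin{lemma}[Open Orbits]\label{lem-mobius}
Let $\cH$ be a connected Lie group of M\"obius transformations of $S^m$, with an open orbit $D$ that is not dense. Then $D$ is a round ball, and the complementary open ball is also an orbit.
\end{lemma}

\begin{proof}
The points where the Lie algebra of $\cH$ fails to span the tangent space form a proper real algebraic subset $Z$, and $D$ is a component of $S^m-Z$. The frontier of $\overline D$ lies in $Z$ and separates $S^m$. So it contains a point near which $Z$ is a smooth hypersurface, with $D$ on exactly one side.

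Let $\lambda_n$ be dilations about this point with ratios tending to infinity. There is an open half-space $U$ whose compact subsets are eventually contained in $\lambda_nD$, while compact subsets of the opposite open half-space eventually miss $\lambda_nD$. Fix $x_0\in D$ and $x_1\in U$, and choose $h_n\in\cH$ so that $f_n=\lambda_nh_n$ takes $x_0$ to $x_1$.

Suppose the $f_n$ diverge. Along a subsequence there are points $a$ and $r$ so that $f_n\to a$ away from $r$ and $f_n^{-1}\to r$ away from $a$. If $r\ne x_0$, then $a=x_1$, and $f_n$ takes points outside $D$ into $\lambda_nD$. If $r=x_0$, then $f_n^{-1}$ takes points outside $\lambda_nD$ into $D$. Both are impossible, since $f_nD=\lambda_nD$.

So a subsequence converges to a M\"obius map $f$, and $f(\overline D)=\overline U$. Then $\cH$ acts by hyperbolic isometries on the ball $f^{-1}U$ with an open orbit, so it is transitive on this ball. It commutes with the reflection in the boundary sphere, so it is also transitive on the complementary ball.
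\end{proof}

\end{document}
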